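# The Kazhdan–Wenzl theorem in all Lie types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected semisimple complex group. We prove that every semisimple rigid monoidal category with the fusion rules of $G$ is the representation category of a Drinfeld–Jimbo quantum group $G_q$, with its associator twisted by a 3-cocycle on the dual of the centre. No braiding, pivotal structure, unitary structure or fibre functor is assumed. The proof is uniform in the type and extends to connected reductive groups with no direct factor $SO(2n+1)$. As applications, we classify the C\*-tensor categories with the fusion rules of $G$, and we answer three questions of Ohn on shape algebras of quantum groups.

## 1. Introduction

Let $G$ be a connected complex reductive group. Write $X$ for its character lattice, $X^+$ for the dominant weights, $\alpha_i$ for the simple roots, $Q\supset Q^+$ for the root lattice and its positive cone, and $W$ for the Weyl group. Put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. We assume:

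**(H)** For every $i$ there is $\lambda\in X$ with $\lambda_i=1$.

This holds for all simply connected groups, for $GL(n)$, and for all simple groups except $SO(2n+1)$, $n\ge1$.

A *category of type $G$* is a $\mathbb C$-linear semisimple rigid monoidal category whose simple objects $V_\lambda$, $\lambda\in X^+$, have the same tensor product multiplicities as the simple $G$-modules. Equivalences are monoidal and preserve the labels $\lambda$.

The standard examples are as follows. A *parameter* $q$ assigns to each component of the Dynkin diagram a number $t\in\mathbb C^\times$ which is either $1$ or not a root of unity. Put $q_i=t^{d_i}$, where $d_i$ is the squared length of $\alpha_i$ divided by that of the short roots of its component. Two parameters are *similar* if they differ by substitutions $t\mapsto\pm t^{\pm1}$. Write $[n]_t=(t^n-t^{-n})/(t-t^{-1})$, extended by continuity to $t=\pm1$.

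Let $\operatorname{Rep}G_q$ be the category of finite-dimensional $X$-graded spaces with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ such that
$$[E_i,F_j]=\delta_{ij}[\mu_i]_{q_i}\quad\text{in degree }\mu. \tag{1}$$
They act on tensor products by $E_i\otimes K_i^{-1}+1\otimes E_i$ and $F_i\otimes1+K_i\otimes F_i$, where $K_i=q_i^{\mu_i}$ in degree $\mu$.

The Serre relations hold automatically on any object $M$. Indeed, for $j\ne i$, $F_j$ is a highest weight vector and $E_j$ a lowest weight vector for suitable adjoint actions of $U_{q_i}(\mathfrak{sl}_2)$ on the finite-dimensional space $\operatorname{End}M$. So this is the usual category of modules over the quantum group, and it is of type $G$ [Ja, Lu].

Every category $\mathcal C$ of type $G$ is graded by $X/Q$. Multiplying its associator by a 3-cocycle $\omega$ on $X/Q$ gives another category $\mathcal C^\omega$ of type $G$.

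**Theorem A.** *Assume* (H). *Every category of type $G$ is equivalent to some $(\operatorname{Rep}G_q)^\omega$. The category determines $q$ up to similarity, and any $q$ in the similarity class can be used. Once $q$ is chosen, the class of $\omega$ in $H^3(X/Q,\mathbb C^\times)$ is unique.*

For example, the only categories of type $G_2$, $F_4$ or $E_8$ are the $\operatorname{Rep}G_q$. In particular they are automatically braided.

**Previous results.** The classification is due to Fröhlich and Kerler for $SL(2)$ [FK] and to Kazhdan and Wenzl for $SL(n)$ [KW]. Jordans gave its C\*-version [Jo]. The groups $SO(3)$ and, in the pivotal case, $SO(4)$ are treated in [EO, CEM].

In the other types, the known results assume a braiding or a ribbon structure:

- Tuba and Wenzl treat $O(N)$ and $Sp(N)$ [TW].
- Copeland treats $SO(N)$ [Co].
- Martirosyan and Wenzl treat $G_2$ [MW].

I know of no earlier classification for $F_4$, $E_6$, $E_7$ or $E_8$, even with a braiding. Neshveyev and Yamashita [NY2] single out as a main open question whether the twists of $\operatorname{Rep}G_q$ exhaust all possibilities beyond $SU(n)$. The uniqueness of $\omega$ appears in [NY1] in the unitary setting, for simple simply connected $G$. The main new statement here is exhaustion.

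**Corollary B.** *Let $G$ be semisimple and satisfy* (H). *Every C\*-tensor category of type $G$ is unitarily equivalent to some $(\operatorname{Rep}G_q)^\omega$ with $q$ positive and $\omega$ unitary.*

For simple $G\neq SO(2n+1)$, it follows that [NY2, Theorems 6.3 and 6.8] classify *all* compact quantum groups of non-Kac type with the fusion rules and dimensions of $G$. For $SU(n)$, this is the solution in [NY1] of the non-Kac case of Woronowicz's problem.

For $G$ simple and simply connected, Ohn [Oh] calls a Hopf algebra a *quantum $G$* if its finite-dimensional comodules form a category of type $G$ and have the classical dimensions. Its *shape algebra* is $\bigoplus_\lambda V_\lambda^*$, with product given by projection onto the top component of a tensor product. The next corollary answers Questions A, B and C of [Oh].

**Corollary C.** *The shape algebra of every quantum $G$ can be normalized to be associative. It is then Koszul, and in particular quadratic.*

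We do not treat the truncated fusion rules at roots of unity, or the groups excluded by (H). For $SO(2n+1)$ the list must be enlarged, since $\operatorname{Rep}OSp(1|2n)$ gives a further example.

**Method.** Following Ohn, we start from the top components $V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$. Section 2 uses them to construct weight spaces. Sections 3–6 determine the associator on the next components $V_{\lambda+\mu-\alpha_i}$. The main difficulty is to exclude degenerate behaviour like that of crystals, which have the right fusion rules but are not rigid. This is done in Sections 4 and 5. Sections 7 and 8 construct the equivalence.

The weight spaces and the operators $E_i,F_i$ are modelled on the treatment of the Drinfeld category by Kazhdan and Lusztig [KL]; see also [NT]. That treatment uses a braiding and an explicit associator, and we have neither.

## 2. Transition maps

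Fix a category $\mathcal C$ of type $G$, which we take to be strict. Reversing the arrows or the tensor product gives categories $\mathcal C^{\rm op}$ and $\mathcal C^{\rm rev}$ of type $G$. The *mirror* of a statement is that statement for $\mathcal C^{\rm rev}$.

A weight $\Lambda$ is *large* if all $\Lambda_j$ are sufficiently large. Fix $\rho\in X$ with all $\rho_j>0$. For $Y\in\mathcal C$, let $Y(\mu)$ be the multiplicity of the weight $\mu$ in the corresponding $G$-module, and put $\dim Y=\sum_\mu Y(\mu)$. We use three standard facts.

- **(F1)** The space $H_\Lambda(Y,\mu)=\operatorname{Hom}(V_{\Lambda+\mu},Y\otimes V_\Lambda)$ has dimension at most $Y(\mu)$, with equality for large $\Lambda$.
- **(F2)** Let $\lambda=\lambda^1+\dots+\lambda^n$. All constituents of $V_{\lambda^1}\otimes\dots\otimes V_{\lambda^n}$ have labels in $\lambda-Q^+$. The object $V_\lambda$ occurs once. The object $V_{\lambda-\alpha_i}$ occurs $\max(r-1,0)$ times, where $r=\#\{k:\lambda^k_i>0\}$.
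- **(F3)** Restriction $H^n(X,\mathbb C^\times)\to H^n(X^+,\mathbb C^\times)$ is bijective, since $\mathbb Z[X]$ is a localization of $\mathbb Z[X^+]$. Antisymmetrization, denoted $\operatorname{Alt}$, identifies these groups with the alternating $n$-characters of $X$. Every class in $H^2$ contains a bicharacter.

Choose $\iota_{\lambda,\mu}:V_{\lambda+\mu}\to V_\lambda\otimes V_\mu$ and $\pi_{\lambda,\mu}$ with $\pi\iota=1$. We omit indices that the context determines. Then
$$(\iota_{\lambda,\mu}\otimes1)\iota_{\lambda+\mu,\nu}=\xi(\lambda,\mu,\nu)\,(1\otimes\iota_{\mu,\nu})\iota_{\lambda,\mu+\nu}$$
for a 3-cocycle $\xi$ on $X^+$.

Given $f:V_{\Lambda'}\to Y\otimes V_\Lambda$, $u:V_{\eta'}\to V_{\Lambda'}\otimes U$ and $v:V_\Lambda\otimes U\to V_\eta$, put
$$(v|f|u)=(1\otimes v)(f\otimes1)u.$$
The *transition map* $T_\kappa:H_\Lambda(Y,\mu)\to H_{\Lambda+\kappa}(Y,\mu)$ is
$$T_\kappa f=(\pi_{\Lambda,\kappa}|f|\iota_{\Lambda+\mu,\kappa}).$$
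It is natural in $Y$, and $T_{\kappa'}T_\kappa$ is a nonzero multiple of $T_{\kappa+\kappa'}$. Its mirror is denoted $T'_\kappa$. Its version in $\mathcal C^{\rm op}$ is $T^\dagger_\kappa g=\pi(g\otimes1)(1\otimes\iota)$.

The product $g*f=(1\otimes f)g$ gives an isomorphism
$$\bigoplus_{\mu'+\mu''=\mu}H_{\Lambda+\mu''}(Y,\mu')\otimes H_\Lambda(Z,\mu'')\;\cong\;H_\Lambda(Y\otimes Z,\mu).$$
Decompose the identity of $V_{\Lambda+\mu''}\otimes V_\kappa$ as $\sum_s i_sp_s$ through simple objects. Then
$$(v|g*f|u)=\sum_s\,(p_s|g|u)*(v|f|i_s). \tag{2}$$
In particular,
$$(\pi|g*f|u)=(\pi|g|u)*T_\kappa f+(\text{terms of $Z$-weight lower than }\mu''). \tag{3}$$
Thus $T_\kappa$ preserves the filtration of $H_\Lambda(Y\otimes Z,\mu)$ by the height of $\mu''$. It acts on the associated graded space as $T_\kappa\otimes T_\kappa$.

**Lemma 1.** *Fix $Y$ and $\mu$. For large $\Lambda$, every $T_\kappa$ is bijective on $H_\Lambda(Y,\mu)$.*

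*Proof.* Let $r_\mu(Y)$ be the dimension of the direct limit of the spaces $H_{\Lambda+n\rho}(Y,\mu)$ under $T_\rho$. By cofinality it equals $\sup_\Lambda\inf_\kappa\operatorname{rank}(T_\kappa|_{H_\Lambda(Y,\mu)})$, so it is independent of $\Lambda$. It is at most $Y(\mu)$.

The function $r=\sum_\mu r_\mu$ is additive on direct sums. It is multiplicative on tensor products, by (3) and the exactness of direct limits. Also $r(V_\lambda)\ge1$, because $T_\kappa\iota_{\lambda,\Lambda}\ne0$.

By Weyl's dimension formula, the constituents of $Y^{\otimes n}$ have dimension at most $Cn^N$ for some constants $C,N$. Hence
$$r(Y)^n=r(Y^{\otimes n})\ge\operatorname{length}(Y^{\otimes n})\ge(\dim Y)^n/(Cn^N).$$
So $r(Y)\ge\dim Y$, and $r_\mu(Y)=Y(\mu)$ for all $\mu$. There is therefore a $\Lambda^0$ such that every $T_\kappa$ has rank $Y(\mu)$ on $H_{\Lambda^0}(Y,\mu)$. By (F1), the lemma holds on $\Lambda^0+X^+$. ∎

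## 3. Four lines

Fix $i$ and put
$$\alpha=\alpha_i,\qquad\Sigma=\{\lambda\in X^+:\lambda_i>0\},\qquad\Sigma_0=\{\lambda\in X^+:\lambda_i=0\}.$$
Choose $\delta\in\Sigma_0$ with $\delta_j>0$ for $j\neq i$. By (H), we can choose $\varpi\in\Sigma$ with $\varpi_i=1$. Let
$$N(\lambda^1,\dots,\lambda^n)=\operatorname{Hom}(V_{\lambda^1+\dots+\lambda^n-\alpha},\,V_{\lambda^1}\otimes\dots\otimes V_{\lambda^n}).$$
For $\lambda,\mu\in\Sigma$, choose a basis vector $\tau_{\lambda,\mu}$ of $N(\lambda,\mu)$. Let $\sigma_{\lambda,\mu}$ be its left inverse.

For $\lambda,\mu,\nu\in\Sigma$, the plane $N(\lambda,\mu,\nu)$ has the two bases
$$A=(\tau\otimes1)\iota,\quad B=(\iota\otimes1)\tau\qquad\text{and}\qquad A'=(1\otimes\tau)\iota,\quad B'=(1\otimes\iota)\tau.$$
The dual bases are $A^*=\pi(\sigma\otimes1)$, $B^*=\sigma(\pi\otimes1)$ and $A'^*=\pi(1\otimes\sigma)$, $B'^*=\sigma(1\otimes\pi)$.

With more factors, let $I,J$ be adjacent intervals of indices. Write $\langle I|J\rangle$ for the vector obtained by composing maps $\iota$ with the $\tau$ that separates $I$ from $J$. It is defined up to a nonzero scalar. When $\xi=1$ it is defined exactly. Thus $A,B,A',B'$ are $\langle1|2\rangle,\langle12|3\rangle,\langle2|3\rangle,\langle1|23\rangle$. We write $\parallel$ for proportionality.

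**Lemma 2.** *The vectors $A,A'$ are always independent. Moreover $T_\kappa\tau_{\lambda,\mu}\neq0$ and $T'_\kappa\tau_{\lambda,\mu}\ne0$ for all $\lambda,\mu\in\Sigma$ and $\kappa\in X^+$.*

*Proof.* For $\kappa\in\Sigma_0$, the nonvanishing follows from (F2).

For $\lambda,\mu,\nu\in\Sigma$, the map $1\otimes\pi$ has kernel $\mathbb CA'$ and sends $A$ to $T_\nu\tau_{\lambda,\mu}$. Together with the mirror statement, this gives
$$T_\nu\tau_{\lambda,\mu}=0\iff A\parallel A'\iff T'_\lambda\tau_{\mu,\nu}=0.$$
Call $\mu$ *null* if this holds for some $\lambda,\nu$. It then holds for all large $\lambda,\nu$. We must show that no weight is null.

Large weights are not null. Indeed, Lemma 1 for $Y=V_\rho$ gives $T_\nu\tau_{\rho,\mu}\ne0$ for all large $\mu$ and all $\nu\in\Sigma$. Hence $T'_\rho\tau_{\mu,\nu}\neq0$, and by iteration $T'_{n\rho}\tau_{\mu,\nu}\ne0$ for all $n$.

If $\mu$ is null, so is $\mu+\delta$, since $T_\delta\tau_{\lambda,\mu}\ne0$.

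If $\mu,\mu'$ are null, so is $\mu+\mu'$. To see this, take $\lambda,\nu$ large. In $N(\lambda,\mu,\mu',\nu)$ we have $\langle1|2\rangle\parallel\langle2|34\rangle$ and $\langle12|3\rangle\parallel\langle3|4\rangle$. The two left sides span the plane with basis $\langle2|3\rangle,\langle1|23\rangle$. The two right sides span the plane with basis $\langle2|3\rangle,\langle23|4\rangle$. These planes therefore coincide. Applying $1\otimes\pi\otimes1$ gives $A\parallel A'$ in $N(\lambda,\mu+\mu',\nu)$.

So a null weight $\mu$ would give large null weights $n(\mu+\delta)$, which is impossible. ∎

Naturality and (3) describe the map $T_\kappa:N(\lambda,\mu,\nu)\to N(\lambda,\mu,\nu+\kappa)$:
$$T_\kappa A=(\tau\otimes1)T_\kappa\iota,\qquad T_\kappa B=(\iota\otimes1)T_\kappa\tau,\qquad T_\kappa A'=T_\kappa\iota*T_\kappa\tau. \tag{4}$$
By Lemma 2, it is an isomorphism that preserves these three lines.

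Call a triple $(\lambda,\mu,\nu)$ in $\Sigma$ *degenerate* if $B\parallel A'$ or $B'\parallel A$.

**Lemma 3.** *If some triple is degenerate, then $(\varpi,\Lambda,\varpi)$ is degenerate for all large $\Lambda$.*

*Proof.* By mirror symmetry, assume $B\parallel A'$ for $(\lambda,\mu,\nu)$. By (4), this condition is independent of $\nu$.

The condition is equivalent to $A^*\parallel B'^*$. That is the same condition for $(\nu,\mu,\lambda)$ in the category with both arrows and tensor product reversed. So it is also independent of $\lambda$.

For $\mu'\in\Sigma$ we now have $\langle123|4\rangle\parallel\langle3|4\rangle\parallel\langle23|4\rangle$ in $N(\lambda,\mu',\mu,\nu)$. Thus the condition holds with middle weight $\mu'+\mu$. ∎

## 4. Dimensions near a wall

By Weyl's character formula, a dimension function on the fusion ring extends to $X$ and vanishes on the wall $\Lambda_i=-1$. Since $\mathcal C$ is not assumed pivotal, we need a substitute for this fact.

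Let $D$ be the monoidal functor $V\mapsto{}^{**}V$. A morphism $a:V\to DV$ has the trace
$$\operatorname{Tr}(a):\ \mathbf 1\to{}^*V\otimes V\to{}^*V\otimes DV\to\mathbf 1.$$
Choose isomorphisms $a_\lambda:V_\lambda\to DV_\lambda$, and put $d(\lambda)=\operatorname{Tr}(a_\lambda)$. Semisimplicity gives $d(\lambda)\ne0$ [EGNO, §§4.7–4.8].

For a morphism $f:Y\to Z$ between tensor products of simple objects, define $\Theta f$ by $a_Zf=D(\Theta f)a_Y$. Here $a_Y,a_Z$ are the corresponding tensor products of the $a_\lambda$. The operation $\Theta$ respects composition and tensor products.

Let $n_{\lambda,\mu}^\eta$ be the trace of $\Theta$ on $\operatorname{Hom}(V_\eta,V_\lambda\otimes V_\mu)$. Then $b_\lambda b_\mu=\sum_\eta n_{\lambda,\mu}^\eta b_\eta$ defines an associative algebra. Decomposing $\operatorname{Tr}(a_\lambda\otimes a_\mu)$ gives
$$d(\lambda)d(\mu)=\sum_\eta n_{\lambda,\mu}^\eta\,d(\eta). \tag{5}$$

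Write $\Theta\iota_{\lambda,\mu}=\psi(\lambda,\mu)\iota_{\lambda,\mu}$. Then $\psi$ is a 2-cocycle. By (F3), we may rescale the $a_\lambda$ so that $\psi$ is a bicharacter of $X$. On $H_\Lambda(V_\nu,\mu)$ we then have $\Theta T_\kappa=\psi(\mu,\kappa)T_\kappa\Theta$. By Lemma 1 and its mirror, for large $\Lambda$,
$$n_{\nu,\Lambda}^{\Lambda+\mu}=n_\nu(\mu)\psi(\mu,\Lambda),\qquad n_{\Lambda,\nu}^{\Lambda+\mu}=n'_\nu(\mu)\psi(\Lambda,\mu). \tag{6}$$
The constants $n_\nu(\mu),n'_\nu(\mu)$ vanish unless $\mu$ is a weight of $V_\nu$. They are nonzero for $\mu\in W\nu$.

Let $\mathbb T$ be the algebra with basis $e^\mu$, $\mu\in X$, and product $e^\mu e^\lambda=\psi(\mu,\lambda)e^{\mu+\lambda}$. Put $\chi_\nu=\sum n_\nu(\mu)e^\mu$ and $\chi'_\nu=\sum n'_\nu(\mu)e^\mu$. Equation (6) says that $b_\nu b_\Lambda$ and $b_\Lambda b_\nu$ have the same coefficients as $\chi_\nu e^\Lambda$ and $e^\Lambda\chi'_\nu$.

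Let $\gamma$ be the dominant root in $W\alpha$. By the Cauchy–Schwarz inequality, the weights $\mu$ of $V_\gamma$ satisfy $|\mu_i|\le2$, and $\mu_i=-2$ only for $\mu=-\alpha$.

**Lemma 4.** *Let $\Lambda,\mu\in X$ satisfy $\Lambda_i\ge1$ and $(\Lambda+\mu)_i\ge0$. For $\ell\gg0$, the first formula in* (6) *holds for $\nu=\gamma$ at the weight $\Lambda+\ell\delta$.*

*Proof.* We compare the two multiplications by means of a wave operator, as in scattering theory.

*Setup.* Let $\mathbb K$ be the ring of complex sequences indexed by $\ell$, modulo those that are eventually zero. Let $M$ be the free $\mathbb K$-module on the symbols $\mathbf b_\Lambda=(b_{\Lambda+\ell\delta})_\ell$, for $\Lambda\in X$ with $\Lambda_i\ge0$. Let $\bar M$ be the free module on $\mathbf e_\Lambda=(e^{\Lambda+\ell\delta})_\ell$, for $\Lambda\in X$. Define $\varepsilon:M\to\bar M$ by $\varepsilon\mathbf b_\Lambda=\mathbf e_\Lambda$.

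Left and right multiplication by $b_\nu$ give operators $L_\nu,R_\nu$ on $M$. Left multiplication by $\chi_\nu$ and right multiplication by $\chi'_\nu$ give operators $\bar L_\nu,\bar R_\nu$ on $\bar M$. All these operators shift indices by weights of $V_\nu$. Left operators commute with right operators. For $S=L_\nu$ or $R_\nu$, equation (6) shows that
$$\Gamma_S=\varepsilon S-\bar S\varepsilon$$
kills $\mathbf b_\Lambda$ whenever $\Lambda_i$ exceeds a constant.

*The wave operator in one chamber.* Let $W'=\{w\in W:w^{-1}\alpha>0\}$, and fix $w\in W'$. Complete $\bar M$ by allowing formal sums supported in finitely many cones $\Lambda-wQ^+$. Say that $\Lambda-w\beta$ has *depth* $\operatorname{ht}\beta$ below $\Lambda$. On the completion, $\bar S$ is inverted by the geometric series at its leading shift $w\nu$. Call $S$ *admissible* if $(w\nu)_i>0$.

Call a linear map $\Gamma$ from $M$ to the completion *small* if there are $\eta\in X$ and constants $c>0$, $c'$ with the following property. Every $\Gamma\mathbf b_\Lambda$ is supported in $\Lambda+\eta-wQ^+$, at depth at least $c\Lambda_i-c'$. Each $\Gamma_S$ is small.

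Let $S$ be admissible. A term of $S^n\mathbf b_\Lambda$ at depth $h$ below $\Lambda+nw\nu$ has $i$-th coordinate at least $\Lambda_i+n-3h$. If $\Gamma$ is small, the contribution of this term to $\bar S^{-n}\Gamma S^n\mathbf b_\Lambda$ lies below $\Lambda+\eta$ at depth at least
$$h+\max\{0,\ c(\Lambda_i+n-3h)-c'\}.$$
This bound grows linearly in $\Lambda_i+n$, uniformly in $h$. Consequently
$$\Omega_S=\lim_n\bar S^{-n}\varepsilon S^n=\varepsilon+\sum_{n\ge0}\bar S^{-n-1}\Gamma_SS^n \tag{7}$$
exists coefficientwise, $\Omega_S-\varepsilon$ is small, and $\Omega_SS=\bar S\Omega_S$.

If $S'$ is any of our operators acting from the other side, then
$$\Omega_SS'-\bar S'\Omega_S=\lim_n\bar S^{-n}\Gamma_{S'}S^n=0.$$
If $S'$ is also admissible, the small map $\Gamma=\Omega_S-\Omega_{S'}$ satisfies $\Gamma=\bar S^{-n}\Gamma S^n$ for all $n$. So it is zero. Hence all admissible $S$ give the same map $\Omega_w$, and this map intertwines every $L_\nu$ with $\bar L_\nu$.

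*Changing the chamber.* Suppose $w,ws_j\in W'$. Choose $\nu$ with $\nu_j=0$ and all other coordinates positive. Then $w\nu=ws_j\nu$. Since $w^{-1}\alpha$ is a positive root other than $\alpha_j$, the operator $L_\nu$ is admissible for both chambers. The series (7) is the same for both, so $\Omega_w=\Omega_{ws_j}$.

The chambers indexed by $W'$ form a half-space, so any two are joined by a gallery inside it. Hence all the $\Omega_w$ equal one map $\Omega$. Both $1$ and $s_iw_0$ lie in $W'$, where $w_0$ is the longest element, and $Q^+\cap s_iw_0Q^+=\mathbb N\alpha$. Therefore $\Omega\mathbf b_\Lambda$ is supported on $\Lambda-\mathbb N\alpha$.

*Conclusion.* Compute (7) with $w=1$ and $S=L_\varpi$. By the last paragraph, only the weights $\varpi$ and $\varpi-\alpha$ of $V_\varpi$ contribute. For the shift $\varpi$, formula (6) always holds. For the shift $\varpi-\alpha$, it holds at every weight in $\Sigma$, by Lemma 2.

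So $\Gamma_S$ contributes only through a shift $\varpi-\alpha$ that starts at $i$-th coordinate $0$. Reaching that coordinate takes at least $\Lambda_i$ earlier shifts $\varpi-\alpha$. Thus $\Omega\mathbf b_\Lambda-\mathbf e_\Lambda$ involves only the $\mathbf e_{\Lambda-k\alpha}$ with $k\ge\Lambda_i+1$. These have $i$-th coordinate at most $-\Lambda_i-2$.

Now let $\Lambda_i\ge1$, and compare the terms with nonnegative $i$-th coordinate in $\Omega L_\gamma\mathbf b_\Lambda=\bar L_\gamma\Omega\mathbf b_\Lambda$. On the left they give $\varepsilon L_\gamma\mathbf b_\Lambda$. On the right they come only from $\bar L_\gamma\mathbf e_\Lambda$, because $\bar L_\gamma$ raises the $i$-th coordinate by at most $2$. ∎

**Proposition 5.** *There is a function $\tilde d:X\to\mathbb C$, equal to $d$ on large weights, with the following properties.*

1. *Any homogeneous polynomial relation among finitely many translates of $\tilde d$ that holds on large weights holds on all of $X$.*
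2. *If $\Lambda_i\ge0$, then $\tilde d(\Lambda+\ell\delta)\neq0$ for $\ell\gg0$. If $\Lambda_i=-1$, then $\tilde d(\Lambda+\ell\delta)=0$ for $\ell\gg0$.*

*Proof.* We first show that the right ideal $I=\sum_\nu(\chi_\nu-d(\nu))\mathbb T$ has finite codimension. The $W$-invariant $\nu$ allow us to reduce exponents modulo $X^W$. Fix a $W$-invariant Euclidean norm on $X/X^W$.

If $\Lambda\in wX^+$ has large norm, then some $(w^{-1}\Lambda)_j$ is large. Let $\nu\in Q$ be a fixed positive multiple of the $j$-th fundamental weight. Then $(\chi_\nu-d(\nu))e^{\Lambda-w\nu}$ is a nonzero multiple of $e^\Lambda$ plus terms $e^{\Lambda-w\beta}$, with $\beta$ in a fixed finite subset of $\alpha_j+Q^+$. These exponents have smaller norm. So finitely many $e^\Lambda$ span $\mathbb T/I$.

Consider germs of linear functionals defined on the $e^\Lambda$ with $\Lambda$ large. They form a right $\mathbb T$-module, with $(\phi\cdot u)(u')=\phi(uu')$. By (5) and (6), the ideal $I$ kills the germ $d:e^\Lambda\mapsto d(\Lambda)$. So $d\cdot\mathbb T$ is finite-dimensional.

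Choose representatives of a basis of $d\cdot\mathbb T$, one of them being $d$. Since $X^+$ is finitely generated, the relations describing the action of all $e^\kappa$, $\kappa\in X^+$, hold for these representatives on a common cone $\Lambda^0+X^+$. Using the representatives, define
$$\tilde d(ue^{\Lambda^0})=(d\cdot u)(e^{\Lambda^0})\qquad(u\in\mathbb T),$$
and put $\tilde d(\Lambda)=\tilde d(e^\Lambda)$. Then $\tilde d=d$ on the cone, and for all $\Lambda\in X$,
$$d(\gamma)\tilde d(\Lambda)=\sum_\mu n_\gamma(\mu)\psi(\mu,\Lambda)\,\tilde d(\Lambda+\mu). \tag{8}$$

The element $e^\rho$ acts invertibly on $d\cdot\mathbb T$. Hence $\psi(\rho,\rho)^{n(n-1)/2}\,\tilde d(\Lambda+n\rho)$ is an exponential polynomial in $n\in\mathbb Z$. The prefactor is independent of $\Lambda$, so it cancels from a homogeneous relation. An exponential polynomial that vanishes for $n\gg0$ vanishes identically. This proves (1).

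For (2), extend $d$ by zero to the wall $\Lambda_i=-1$. By (5) and Lemma 4, this extension satisfies (8) at $\Lambda+\ell\delta$ whenever $\Lambda_i\ge1$ and $\ell\gg0$. Equation (8) determines the value at $\Lambda-\alpha$ from values with larger $i$-th coordinate. Descending induction on that coordinate gives $\tilde d(\Lambda+\ell\delta)=d(\Lambda+\ell\delta)$ for $\Lambda_i\ge-1$ and $\ell\gg0$. ∎

## 5. Nondegeneracy

**Proposition 6.** *No triple is degenerate.*

*Proof.* The argument is an analogue of the Gindikin–Karpelevich factorization along a gallery of chambers. Write $T=T_\varpi$.

Let $\mu=w\nu\in X$ with $\nu$ dominant, and let $\Lambda$ be large. Choose nonzero morphisms $f:V_{\Lambda+\mu}\to V_\nu\otimes V_\Lambda$ and $g:V_\nu\otimes V_\Lambda\to V_{\Lambda+\mu}$. Both are unique up to scalars. Put
$$p_\mu(\Lambda)=\frac{(T^\dagger g)(Tf)}{gf}.$$
This scalar is nonzero, by Lemma 1 for $\mathcal C$ and $\mathcal C^{\rm op}$. We regard $p_\mu$ as a germ on large weights, and write $\Delta_\eta h(\Lambda)=h(\Lambda+\eta)/h(\Lambda)$. We need three facts.

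*(a) If $\mu,\mu'$ lie in a common closed chamber, then $\Delta_{\mu'}p_\mu=\Delta_\mu p_{\mu'}$.*

Write $\mu=w\nu$ and $\mu'=w\nu'$. The weight $\mu+\mu'$ has multiplicity one in $V_\nu\otimes V_{\nu'}$ and belongs to $V_{\nu+\nu'}$. So (3) has no lower terms, and
$$p_{\mu+\mu'}(\Lambda)=p_\mu(\Lambda+\mu')\,p_{\mu'}(\Lambda).$$
The left side is symmetric in $\mu,\mu'$, which gives (a).

*(b) If $\nu$ is dominant, then $p_{-\nu}(\Lambda+\nu)=\psi(\nu,\varpi)\,\Delta_\varpi\Delta_\nu d(\Lambda)$.*

Use the object ${}^*V_\nu$ and the morphisms
$$f_\Lambda=(1\otimes\pi_{\nu,\Lambda})(\mathrm{coev}\otimes1),\qquad g_\Lambda=(\mathrm{ev}(1\otimes a_\nu)\otimes1)(1\otimes\iota_{\nu,\Lambda}).$$
Then $Tf_\Lambda=\xi(\nu,\Lambda,\varpi)^{-1}f_{\Lambda+\varpi}$ and $T^\dagger g_\Lambda=\xi(\nu,\Lambda,\varpi)\,g_{\Lambda+\varpi}$. The scalar $g_\Lambda f_\Lambda$ is a partial trace, so
$$(g_\Lambda f_\Lambda)\,d(\Lambda)=\operatorname{Tr}\big((a_\nu\otimes a_\Lambda)\iota\pi\big)=\psi(\nu,\Lambda)\,d(\nu+\Lambda).$$
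This gives (b).

*(c) If $(\varpi,\Lambda,\varpi)$ is degenerate, then $p_{\varpi-\alpha}(\Lambda)=1$.*

Here $\varpi-\alpha=s_i\varpi$. Taking $f=\tau_{\varpi,\Lambda}$ and $g=\sigma_{\varpi,\Lambda}$ gives
$$p_{\varpi-\alpha}(\Lambda)=A^*(B')\,B'^*(A)=1-A^*(A')\,A'^*(A).$$
The last product vanishes for a degenerate triple.

Now suppose that some triple is degenerate. By Lemma 3 and (c), $p_{\mu^1}=1$ for $\mu^1=s_i\varpi$. Join $s_iX^+$ to $-X^+$ by a gallery in the half-space $\mu_i\le0$. Choose a weight in the relative interior of each face that it crosses.

This gives weights $\mu^1,\dots,\mu^r$, all with negative $i$-th coordinate. Consecutive ones lie in a common chamber, and $-\mu^r$ is dominant. By (a) and induction,
$$\Delta_{\mu^1}\cdots\Delta_{\mu^{r-1}}\,p_{\mu^r}=1.$$

Put $\eta^0=\varpi$ and $\eta^k=-\mu^k$. All these weights have positive $i$-th coordinate. By (b), $\Delta_{\eta^0}\cdots\Delta_{\eta^r}d$ is a nonzero constant. For $J\subset\{0,\dots,r\}$ write $\eta^J=\sum_{k\in J}\eta^k$. Proposition 5(1) gives a constant $c\ne0$ such that, for all $\Lambda\in X$,
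$$\prod_{|J|\text{ even}}\tilde d(\Lambda+\eta^J)=c\prod_{|J|\text{ odd}}\tilde d(\Lambda+\eta^J).$$

Evaluate this at $\Lambda+\ell\delta$ with $\Lambda_i=-1$ and $\ell\gg0$. By Proposition 5(2), the factor with $J=\emptyset$ is zero and all the other factors are nonzero. This is a contradiction. ∎

## 6. A normal form

**Lemma 7.** *We have $\operatorname{Alt}\xi(\alpha,\cdot,\cdot)=1$.*

*Proof.* Fix $\nu\in\Sigma_0$, and put $c_\lambda=\iota_{\lambda,\nu}\pi_{\nu,\lambda}$. For $Y=V_{\lambda^1}\otimes\dots\otimes V_{\lambda^n}$, composing these maps gives $c_Y:V_\nu\otimes Y\to Y\otimes V_\nu$.

Let $f:V_\eta\to Y$, where $\eta$ is $\sum\lambda^k$ or $\sum\lambda^k-\alpha$. By (F2), there is a unique $\Phi f:V_\eta\to Y$ with
$$(\Phi f\otimes1)\iota_{\eta,\nu}=c_Y(1\otimes f)\iota_{\nu,\eta}.$$
No product $V_\nu\otimes V_{\eta'}$ contains $V_{\nu+\eta'-\alpha}$, so only top components of such products contribute here. It follows that $\Phi$ respects the compositions that define $A,B,A',B'$.

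Write $\Phi\iota_{\lambda,\mu}=\varphi(\lambda,\mu)\iota_{\lambda,\mu}$. The definition of $\xi$ gives
$$\varphi(\lambda,\mu)=\frac{\xi(\lambda,\nu,\mu)}{\xi(\nu,\lambda,\mu)\,\xi(\lambda,\mu,\nu)},\qquad\text{so}\qquad\frac{\varphi(\mu,\lambda)}{\varphi(\lambda,\mu)}=\operatorname{Alt}\xi(\nu,\lambda,\mu).$$

Let $\lambda\in\Sigma$. By Lemma 2 and Proposition 6, the vectors $A,B,A'$ span three distinct lines in $N(\lambda,\lambda,\lambda)$. The map $\Phi$ preserves them, so it is a scalar there. Comparing its values on $A$ and $A'$ gives $\varphi(2\lambda-\alpha,\lambda)=\varphi(\lambda,2\lambda-\alpha)$. That is, $\operatorname{Alt}\xi(\nu,\lambda,\alpha)=1$.

The set $\Sigma$ generates $X$, the set $\Sigma_0$ generates $\ker\alpha^\vee$, and $X/\ker\alpha^\vee$ is cyclic. The lemma follows. ∎

Since this holds for every $i$, $\operatorname{Alt}\xi$ descends to $X/Q$. An alternating 3-character of a finitely generated abelian group is the antisymmetrization of a 3-character: order a set of cyclic generators, and keep only the values on increasing triples. Twist $\mathcal C$ by such a cocycle so that $\operatorname{Alt}\xi=1$. By (F3), we can then rescale the $\iota$ so that
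$$\xi=1.$$

The maps $T_\kappa$ and $T'_\kappa$ are now multiplicative in $\kappa$ and commute with each other. By Lemma 2, we may normalize the $\tau$ so that $T_\kappa\tau_{\lambda,\mu}=\tau_{\lambda,\mu+\kappa}$ and $T'_\kappa\tau_{\lambda,\mu}=\tau_{\kappa+\lambda,\mu}$. Applying $\pi\otimes1$ and $1\otimes\pi$ then shows that
$$B=A'+xA,\qquad B'=A+yA' \tag{9}$$
for some scalars $x,y$. They are nonzero by Proposition 6. By (4) and its mirror, $x=x(\lambda,\mu)$ is independent of $\nu$, and $y=y(\mu,\nu)$ is independent of $\lambda$.

**Proposition 8.** *There are a character $k_i$ of $X$ and a number $q_i$, equal to $\pm1$ or not a root of unity, such that*
$$x(\lambda,\mu)=k_i(\mu)^{-1}\frac{[\lambda]_i}{[\lambda+\mu]_i},\qquad y(\mu,\nu)=k_i(\mu)\frac{[\nu]_i}{[\mu+\nu]_i}. \tag{10}$$
*Here $[\lambda]_i$ means $[\lambda_i]_{q_i}$.*

*Proof.* With four factors, expand $\langle123|4\rangle$ in the basis $\langle1|2\rangle,\langle2|3\rangle,\langle3|4\rangle$ using (9). Do this in two ways, splitting $123$ as $12,3$ and as $1,23$. Comparing coefficients gives
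$$x(\lambda,\mu)\,x(\lambda+\mu,\nu)=x(\lambda,\mu+\nu), \tag{11}$$
$$x(\lambda+\mu,\nu)=x(\mu,\nu)+x(\lambda,\mu+\nu)\,y(\mu,\nu). \tag{12}$$

Put $m(\lambda)=x(\lambda,\varpi)/x(\varpi,\lambda)$. Then (11) gives $x(\lambda,\mu)=m(\lambda)/m(\lambda+\mu)$, and (12) becomes
$$m(\lambda+\mu)m(\mu+\nu)-m(\mu)m(\lambda+\mu+\nu)=m(\lambda)m(\mu+\nu)\,y(\mu,\nu). \tag{13}$$
The left side is symmetric in $\lambda,\nu$. Hence $y(\mu,\nu)=\zeta(\mu)m(\nu)/m(\mu+\nu)$ for some function $\zeta$. The mirror of (11) shows that $\zeta$ is multiplicative.

Let $\kappa\in\Sigma_0$. The map $T'_\kappa$ sends $A,A'$ to $A,A'$. By (F2), it also preserves the line of $B$. So $x(\kappa+\lambda,\mu)=x(\lambda,\mu)$, which means that $m(\lambda+\kappa)/m(\lambda)$ is independent of $\lambda$. Consequently $m(\lambda)=k(\lambda)s(\lambda_i)$, for a character $k$ of $X$ and a function $s$.

By (13), $\zeta/k^2$ depends only on the $i$-th coordinate. Move an exponential factor from $s$ to $k$, and rescale $m$ by a constant, so that $\zeta=k^2$ and $s(1)=1$. Equation (13) with $\mu=\nu=\varpi$ now reads
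$$s(n+2)=s(2)s(n+1)-s(n).$$
So $s(n)=[n]_{q_i}$, where $q_i+q_i^{-1}=s(2)$. The condition on $q_i$ holds because $s$ never vanishes. ∎

The data in (10) are unchanged if we invert $q_i$. They are also unchanged if we replace $(q_i,k_i(\lambda))$ by $(-q_i,(-1)^{\lambda_i}k_i(\lambda))$.

## 7. The quantum group action

Put
$$\mathcal F(Y)=\bigoplus_\mu\mathcal F(Y)_\mu,\qquad\mathcal F(Y)_\mu=\varinjlim_\Lambda H_\Lambda(Y,\mu).$$
By Lemma 1, $\dim\mathcal F(Y)_\mu=Y(\mu)$. Write $\bar f$ for the class of $f$, and put $m_i(\lambda)=k_i(\lambda)[\lambda]_i$. We now add the index $i$ to the notation $\tau,\sigma,A,B,x,y$.

Let $f\in H_\Lambda(Y,\mu)$ with $\Lambda$ large, let $\Lambda'=\Lambda+\mu$, and let $\kappa$ have all coordinates positive. Define
$$F_i\bar f=m_i(\Lambda')\;\overline{(\pi|f|\tau^i_{\Lambda',\kappa})},\qquad E_i\bar f=-\frac{[\Lambda+\kappa]_i}{k_i(\Lambda)[\kappa]_i}\;\overline{(\sigma^i_{\Lambda,\kappa}|f|\iota)}.$$

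**Lemma 9.** *These operators are well defined and natural in $Y$. On $\mathcal F(Y)_\mu$ they satisfy $[E_i,F_j]=\delta_{ij}m_i(\mu)$.*

*Proof.* Naturality is clear. Two successive steps $\kappa,\kappa'$ give an expression $(v|f|u)$ with $U=V_\kappa\otimes V_{\kappa'}$. Here $u$ belongs to the triple $(\Lambda',\kappa,\kappa')$, and $v$ belongs to $(\Lambda,\kappa,\kappa')$. From (9) and (10),
$$A=B'-yA',\qquad B=xB'+(1-xy)A',$$
$$A^*=(1-xy)B'^*-xA'^*,\qquad B^*=yB'^*+A'^*,$$
$$1-x_i(\lambda,\mu)y_i(\mu,\nu)=\frac{[\mu]_i\,[\lambda+\mu+\nu]_i}{[\lambda+\mu]_i\,[\mu+\nu]_i}.$$
Put $\eta=\kappa+\kappa'$. We have $(\pi|f|A')=0$ and $(A'^*|f|\iota)=0$. So the choices $u=A,B$ and $v=A^*,B^*$ give, respectively,
$$T_{\kappa'}(\pi|f|\tau_{\Lambda',\kappa})=(\pi|f|\tau_{\Lambda',\eta}),$$
$$(\pi|T_\kappa f|\tau_{\Lambda'+\kappa,\kappa'})=x(\Lambda',\kappa)\,(\pi|f|\tau_{\Lambda',\eta}),$$
$$T_{\kappa'}(\sigma_{\Lambda,\kappa}|f|\iota)=\big(1-x(\Lambda,\kappa)y(\kappa,\kappa')\big)\,(\sigma_{\Lambda,\eta}|f|\iota),$$
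$$(\sigma_{\Lambda+\kappa,\kappa'}|T_\kappa f|\iota)=y(\kappa,\kappa')\,(\sigma_{\Lambda,\eta}|f|\iota).$$
By (10), these say exactly that the definitions are independent of $\kappa$ and of the representative $f$.

The vectors $E_iF_j\bar f$ and $F_jE_i\bar f$ are multiples of the classes of $(B_i^*|f|A_j)$ and $(A_i^*|f|B_j)$. Expand these in the primed bases. The mixed terms vanish, and $(A_i'^*|f|A'_j)$ has class $\delta_{ij}\bar f$. Let $h$ be the class of $(B_i'^*|f|B'_j)$, and put $c=-m_j(\Lambda')[\Lambda+\eta]_i/(k_i(\Lambda)[\eta]_i)$. We obtain
$$E_iF_j\bar f=ch+\delta_{ij}k_i(\mu)\frac{[\Lambda']_i[\Lambda+\eta]_i}{[\eta]_i}\bar f,$$
$$F_jE_i\bar f=ch+\delta_{ij}k_i(\mu)\frac{[\Lambda]_i[\Lambda'+\eta]_i}{[\eta]_i}\bar f.$$
The result follows from the identity
$$[a][b+n]-[b][a+n]=[a-b][n]. \tag{14}$$
∎

**Lemma 10.** *The data $(q_i,k_i)$ can be chosen so that the $q_i$ come from a parameter $q$, and so that $k_i(\alpha_i)=1$ and $k_i(\alpha_j)k_j(\alpha_i)=1$ for all $i,j$.*

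*Proof.* Let $v$ be a nonzero vector in $\mathcal F(V_\lambda)_\lambda$. It is killed by all the $E_j$.

If $\lambda_i=1$, then $F_iv\ne0$ and $F_i^2v=0$. Applying $E_i$ gives $m_i(\lambda)+m_i(\lambda-\alpha_i)=0$. Hence $k_i(\alpha_i)=1$.

Now let $i\ne j$ and take $\lambda$ large. Put $u=k_i(\alpha_j)$ and $z=k_i(\alpha_j)k_j(\alpha_i)$. Applying $E_i$ and $E_j$ shows that $F_iF_jv$ and $F_jF_iv$ are independent unless
$$m_i(\lambda-\alpha_j)\,m_j(\lambda-\alpha_i)=m_i(\lambda)\,m_j(\lambda). \tag{15}$$
If $i,j$ are not adjacent, their weight space has dimension one. So (15) holds, and $z=1$.

Suppose that $(\alpha_j)_i=-1$ and $(\alpha_i)_j=-r$. Put $n=\lambda_i$ and $p=\lambda_j$. For fixed $p$, equation (15) holds for at most one $n$, because the ratios $[n+1]_{q_i}/[n]_{q_i}$ are distinct by (14). So for infinitely many $p$ we can choose a large $\lambda$ for which (15) fails.

The weight $\lambda-2\alpha_i-\alpha_j$ has multiplicity two. Hence there is a nontrivial relation
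$$c_0F_i^2F_jv+c_1F_iF_jF_iv+c_2F_jF_i^2v=0.$$
Applying $E_i$ gives, with brackets taken at $q_i$,
$$[n]\big(u^{-1}[2]c_0+c_1\big)F_iF_jv+[n-1]\big(u^{-1}c_1+[2]c_2\big)F_jF_iv=0.$$
So we may take $(c_0,c_1,c_2)=(u,-[2]_{q_i},u^{-1})$. Since $F_i^2v\neq0$, applying $E_j$ gives
$$z[p]_{q_j}-[2]_{q_i}[p+r]_{q_j}+z^{-1}[p+2r]_{q_j}=0.$$
Substitute $[p+2r]=(q_j^r+q_j^{-r})[p+r]-[p]$. By (14), the vectors $([p],[p+r])$ for two different values of $p$ are independent. Therefore
$$z^2=1,\qquad z\,(q_i+q_i^{-1})=q_j^r+q_j^{-r}.$$

In each component of the Dynkin diagram, start at a short simple root. Make any of the permitted choices of its number $q_j$, other than $-1$. Then move outward through the tree. Each new vertex $i$ is attached to an earlier vertex $j$ with $(\alpha_j)_i=-1$, so changing the sign of $q_i$ changes the sign of $z$. Choose the sign that gives $z=1$. After inverting $q_i$ if necessary, we have $q_i=q_j^r$. ∎

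The free initial choice shows that any parameter in the similarity class can be obtained.

**Lemma 11.** *After a further twist of $\mathcal C$, we may assume that $\xi=1$ and that* (9) *and* (10) *hold with all $k_i=1$.*

*Proof.* Extend $\alpha_i\mapsto k_i$ multiplicatively to $\beta\mapsto k_\beta$ for $\beta\in Q$. By Lemma 10, $k_\beta(\beta')$ is alternating on $Q$. So there is a bicharacter $\varphi_0$ of $Q$ with $\varphi_0(\beta,\beta')/\varphi_0(\beta',\beta)=k_\beta(\beta')$. Extend it to $X$, using the divisibility of $\mathbb C^\times$. Then
$$k'_\beta(\mu)=k_\beta(\mu)\varphi_0(\mu,\beta)/\varphi_0(\beta,\mu)$$
is trivial for $\mu\in Q$.

Choose a map $b:X\to Q$ with $b(0)=0$ and $b(\lambda+\beta)=b(\lambda)+\beta$. Put $\varphi(\lambda,\mu)=\varphi_0(\lambda,\mu)k'_{b(\lambda)}(\mu)$. For $\beta\in Q$, the functions $\varphi(\beta,\cdot)$ and $\varphi(\cdot,\beta)$ are characters whose ratio is $k_\beta$. Moreover
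$$\varphi(\lambda+\beta,\mu)=\varphi(\lambda,\mu)\varphi(\beta,\mu),\qquad\varphi(\lambda,\mu+\beta)=\varphi(\lambda,\mu)\varphi(\lambda,\beta).$$
Hence the coboundary $\partial\varphi$ descends to $X/Q$.

Multiply $\iota_{\lambda,\mu}$ by $\varphi(\lambda,\mu)$, and twist the associator by the power $(\partial\varphi)^{\pm1}$ that keeps $\xi=1$. For $\alpha=\alpha_i$, multiply $\tau^i_{\lambda,\mu}$ by $\varphi(\lambda,\mu)\varphi(\lambda,\alpha)^{-1}\varphi(\alpha,\mu)^{-1}$. Up to a common factor:

- $A$ and $B'$ are multiplied by $\varphi(\lambda,\alpha)^{-1}\varphi(\alpha,\mu+\nu)^{-1}$;
- $B$ and $A'$ are multiplied by $\varphi(\lambda+\mu,\alpha)^{-1}\varphi(\alpha,\nu)^{-1}$.

So (9) and (10) still hold, with $k_i(\mu)$ replaced by $k_i(\mu)\varphi(\mu,\alpha)/\varphi(\alpha,\mu)=1$. ∎

For the twisted category, Lemma 9 gives the relations (1). Thus $\mathcal F$ is a functor to $\operatorname{Rep}G_q$. The module $\mathcal F(V_\lambda)$ has the Weyl character of $\lambda$, so it is the simple module of highest weight $\lambda$. Hence $\mathcal F$ is an equivalence of linear categories.

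## 8. Proof of Theorem A

### The tensor structure

The maps $\iota_{\lambda,\Lambda}$ represent a highest weight vector $v_\lambda\in\mathcal F(V_\lambda)$. Define
$$j_\lambda:\mathcal F(Z)\to\mathcal F(V_\lambda\otimes Z),\qquad\bar f\mapsto\overline{\iota*f}.$$
Take $g=\iota$ and $u=\iota$ in (2). Only the top component contributes, since $V_\lambda$ has no weight above $\lambda$. So $j_\lambda$ is well defined and commutes with every $E_i$.

Similarly, let $Z'$ be simple, and let $h$ represent a lowest weight vector $v_-\in\mathcal F(Z')$. Define
$$r:\mathcal F(Y)\to\mathcal F(Y\otimes Z'),\qquad\bar g\mapsto\overline{g*h}.$$
Here (3) has no lower terms. So $r$ is well defined and commutes with every $F_i$. The associativity of $*$ gives
$$j_\lambda(v_-)=r(v_\lambda),\qquad j_\lambda r=rj_\lambda. \tag{16}$$

The map $j_\lambda$ is a highest weight vector of weight $\lambda$ in the finite-dimensional module $\operatorname{Hom}_{\mathbb C}(\mathcal F(Z),\mathcal F(V_\lambda\otimes Z))$. Hence there is a unique module map
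$$J:\mathcal F(V_\lambda)\otimes\mathcal F(Z)\to\mathcal F(V_\lambda\otimes Z)\qquad\text{with}\qquad J(v_\lambda\otimes z)=j_\lambda(z).$$
By additivity, these maps extend to a natural transformation $J_{Y,Z}$.

*$J$ is bijective.* Filter both sides by the height of the $Z$-weight. By (3), both associated graded spaces are $\mathcal F(V_\lambda)\otimes\mathcal F(Z)$, and $F_i$ acts on both as $F_i\otimes1$. Each step of the filtration of the source is generated under the $F_i$ by the vectors $v_\lambda\otimes z$ that it contains. So $J$ preserves the filtrations. The map $\operatorname{gr}J$ commutes with the $F_i\otimes1$ and fixes every $v_\lambda\otimes z$. It is therefore the identity.

*$J$ is associative.* First, $J(y\otimes v_-)=r(y)$ for all $y$. Indeed, both sides commute with the $F_i$, and by (16) they agree on highest weight vectors.

Next, the vectors $v_\lambda\otimes z\otimes v_-$ generate the module $\mathcal F(V_\lambda)\otimes\mathcal F(Z)\otimes\mathcal F(Z')$: apply first the $E_i$ and then the $F_i$. On such a vector, $J(J\otimes1)$ gives $rj_\lambda(z)$ and $J(1\otimes J)$ gives $j_\lambda r(z)$. These agree by (16).

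Finally, $J_{\mathbf 1,Z}$ identifies $\mathcal F(\mathbf 1)=\mathbb Cv_0$ with the unit. So $(\mathcal F,J)$ is a monoidal equivalence. Undoing the twists of Sections 6 and 7 shows that the original category is equivalent to some $(\operatorname{Rep}G_q)^\omega$.

### Uniqueness

The number $A^*(A')A'^*(A)=xy$ is a cross-ratio of the four lines. So it is unchanged by twists and equivalences. In $\operatorname{Rep}G_q$, its value on $(\varpi,\varpi,\varpi)$ is $[2]_{q_i}^{-2}$, by the Temperley–Lieb relation. This determines $q$ up to similarity.

It remains to show that $(\operatorname{Rep}G_q)^\omega\simeq\operatorname{Rep}G_q$ forces a normalized cocycle $\omega$ to be a coboundary on $X/Q$. Such an equivalence multiplies the standard maps $\iota$ by scalars $\varphi(\lambda,\mu)$ with $\partial\varphi=\omega^{\pm1}$. By (F3), after changing $\varphi$ by a coboundary, we may assume that it is defined on all of $X$, is normalized, and satisfies the same equation.

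The equivalence preserves the four lines in $N(\lambda,\lambda,\lambda)$, so it acts there as a scalar. Comparing $A$ and $A'$ gives, for $\lambda\in\Sigma$,
$$\frac{\varphi(2\lambda-\alpha,\lambda)}{\varphi(2\lambda,\lambda)}=\frac{\varphi(\lambda,2\lambda-\alpha)}{\varphi(\lambda,2\lambda)}.$$
We have $\partial\varphi=1$ whenever an argument lies in $Q$. Hence $\varphi(\beta,\lambda)/\varphi(\lambda,\beta)$ is bimultiplicative on $Q\times X$. For the same reason, the displayed equation says that this ratio is $1$ at $(-\alpha,\lambda)$. So the ratio is identically $1$.

In particular, $\varphi|_{Q\times Q}$ is a symmetric cocycle, and a coboundary makes it $1$. Then $\varphi|_{Q\times X}$ is a 1-cocycle for the free action of $Q$ on $X$, and a further coboundary makes it $1$. Now $\varphi|_{X\times Q}=1$ as well. The equation for $\partial\varphi$ shows that $\varphi$ is $Q$-periodic in both variables. Thus $\omega$ is a coboundary on $X/Q$. ∎

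## 9. Proofs of the corollaries

*Proof of Corollary B.* In a C\*-tensor category we have $A\perp B$ and $A'\perp B'$. So $xy$ is the squared cosine of the angle between $A$ and $A'$. On the triple $(\varpi,(n-1)\varpi,\varpi)$ this gives $0<[n]_{q_i}^{-2}\le1$ for all $n\ge2$.

The case $n=2$ shows that $q_i$ is real or has modulus one. A nonreal $q_i$ of modulus one is excluded, since then $\inf_n|[n]_{q_i}|=0$. So we can choose $q$ positive. Since $X/Q$ is finite, we can choose $\omega$ unitary.

The equivalence can be made unitary by polar decomposition, as in [NT, §1]. Replace $\mathcal F$ by an isomorphic \*-functor. Since $\mathcal F$ is full, naturality shows that $|J_{Y\otimes Z,Z'}|$ commutes with $|J^*_{Y,Z}|\otimes1$, and likewise for the other bracketing. Hence the unitary parts of the maps $J$ again satisfy the associativity equation. ∎

When $q=1$, the quantum dimensions are the classical ones. So a compact quantum group of non-Kac type with the classical dimensions has $q\ne1$, which is the case classified in [NY2].

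*Proof of Corollary C.* For simple $G$, the group $X/Q$ has at most two generators. By Lemma 7, $\operatorname{Alt}\xi=1$. By (F3), the $\iota$ can therefore be chosen coassociative without twisting. Their transposes make the shape algebra associative.

The degree $\lambda$ part of its bar complex is dual to the underlying complex of vector spaces of
$$C^n=\bigoplus_{\substack{\lambda^1+\dots+\lambda^n=\lambda\\ \lambda^k\neq0}}V_{\lambda^1}\otimes\dots\otimes V_{\lambda^n},\qquad\partial=\sum\pm\,1\otimes\iota\otimes1.$$
Koszulity means that this complex is exact except in degree $n=\sum_j\lambda_j$. By Theorem A, we may check this in a twist of $\operatorname{Rep}G_q$. Rescaling the summands identifies the complex with the one built from the standard maps $\iota$ in $\operatorname{Rep}G_q$.

These tensor products have canonical bases over $\mathbb Z[v^{\pm1}]$. Each map $1\otimes\iota\otimes1$ sends canonical basis vectors to canonical basis vectors [Lu, 27.1.7 and §27.3]. So the differentials are integer matrices independent of $v$, and exactness at $q$ is equivalent to exactness at $q=1$.

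At $q=1$, the shape algebra is the multihomogeneous coordinate ring of the flag variety. This ring is Koszul, by the theorem of Inamdar–Mehta and Bezrukavnikov [BK, Theorem 3.5.3]. ∎
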